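\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\dF}{d_{\mathrm F}}
\newcommand{\Er}{\mathsf E}
\newcommand{\cc}{\mathsf c}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\LE}{\operatorname{LE}}
\newcommand{\dist}{\operatorname{dist}}
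\newcommand{\diam}{\operatorname{diam}}
\newcommand{\NCap}{\operatorname{Cap}}

\title[The loop-erasure of Brownian motion]{The loop-erasure of Brownian motion:\\ pathwise uniqueness and universality\\ in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in dimensions two and three, a Brownian path determines its chronological loop-erasure. Exactly one adapted process of simple curves obeys the rule by which loops are erased, and it is the limit of a deterministic algorithm applied to the path. Whenever uniformly elliptic reversible walks converge to the Brownian motion, their loop-erasures converge in probability to this curve. For simple random walk the rate is polynomial. In three dimensions this strengthens the characterization in law of Cai--Li--Shiraishi to a pathwise one. In two dimensions it answers a question of Lawler--Schramm--Werner.
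\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection*{Background and motivation}
Deleting the loops of a random walk as they appear produces loop-erased random walk (LERW) \cite{Lawler80}. A Brownian path in dimension two or three has no first loop, so this procedure has no direct continuum meaning. Decisions taken at microscopic scales could conceivably affect the macroscopic outcome.

In the plane, Lawler--Schramm--Werner \cite{LSW04} proved convergence of LERW to $\mathrm{SLE}_2$. They asked whether, in a joint limit of the walk and its erasure, the $\mathrm{SLE}_2$ is a function of the Brownian motion. Zhan \cite{Zhan} constructed a loop-erasure of planar Brownian motion by a coupling, leaving open its uniqueness and the existence of a deterministic algorithm. Berestycki--Sauzedde \cite{BS26} identified the joint limit. Universality on planar graphs is due to Yadin--Yehudayoff \cite{YY}.

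In three dimensions the scaling limit was constructed by Kozma \cite{Kozma}, whose argument is quantitative along dyadic meshes. Sapozhnikov--Shiraishi \cite{SS18} showed that adding the loops of an independent Brownian loop soup that meet the limit recovers the law of the Brownian range. Using the Green-function test of Cai \cite{Cai26}, Cai--Li--Shiraishi \cite[Theorem~1.1]{CLS} proved that in a bounded Lipschitz domain exactly one law $\mathfrak m$ on curves has this recovery property, and that LERW on $\delta\Z^3$ converges to $\mathfrak m$ in the Hausdorff topology. This identifies the curve in distribution. They list the pathwise question as open in both dimensions, announce work with Croydon on universality, and note that they obtain no power-law rate.

Here we build the curve from the Brownian path itself. The proofs of our two theorems use none of the convergence results above.

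\subsection*{Main results}
Let $d\in\{2,3\}$, and let $W$ be a standard Brownian motion from $0$ with respect to a filtration $(\mathcal F_t)$. Curves are taken modulo increasing reparametrization, with the Fr\'echet distance $\dF$.

A \emph{loop-erasure process} of $W$ is a jointly measurable adapted family $(\sigma_t)_{t\ge0}$ of simple curves, with $\sigma_t$ going from $0$ to $W_t$, such that for each pair $t<t'$, almost surely,
\begin{equation}\label{eq:rule}
\begin{gathered}
\sigma_{t'}\text{ follows }\sigma_t\text{ up to the first point of }\sigma_t\text{ lying in }W[t,t'],\\
\text{and from there on stays in }W[t,t'].
\end{gathered}
\end{equation}
For a walk on a graph, this rule defines the chronological loop-erasure $\LE$.

The algorithm is as follows. For $a>0$ and a continuous $\omega:[0,t]\to\R^d$, put
\[
v_0=0,\qquad v_{k+1}=\max\{v\le t:|\omega(v)-\omega(v_k)|\le a\},
\]
and stop when $v_{k+1}=t$. The \emph{$a$-erasure} $\Er_a(\omega)$ is the polygon through $\omega(v_0),\dots,\omega(v_k),\omega(t)$.

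Call a random time $\tau\in(0,\infty)$, measurable with respect to $W$, \emph{fresh} if $W_\tau\notin W[0,\tau)$ almost surely. Deterministic times are fresh, and so is the exit time $\tau_D$ of any bounded open set $D\ni0$.

\begin{theorem}\label{thm:main}
For every fresh time $\tau$, the curves $\Er_a(W[0,\tau])$ converge in probability as $a\downarrow0$. The limit $\Lambda_\tau$ is a measurable function of $W[0,\tau]$. It is a simple curve from $0$ to $W_\tau$ in $W[0,\tau]$, along which the time of the last visit by $W[0,\tau]$ is strictly increasing.

The family $(\Lambda_t)$ is a loop-erasure process. Every loop-erasure process $\sigma$ of $W$, in any filtration for which $W$ is a Brownian motion, satisfies $\sigma_t=\Lambda_t$ almost surely for each $t$.
\end{theorem}

An \emph{$L$-network of mesh $\delta$} is a set of vertices in $\R^d$ with symmetric jump rates $\cc(x,y)$ such that:
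\begin{itemize}
\item distinct vertices are at least $\delta$ apart, and every point is within $L\delta$ of a vertex;
\item if $\cc(x,y)>0$, then $|x-y|\le L\delta$ and $L^{-1}\le\delta^2\cc(x,y)\le L$;
\item any two vertices $x,y$ are joined by a path of at most $L|x-y|/\delta$ edges.
\end{itemize}
Its walk is the continuous-time chain with these rates. Planarity and periodicity are not assumed.

\begin{theorem}\label{thm:univ}
Fix $L$. Let $X^\delta$ be walks on $L$-networks of mesh $\delta\to0$, coupled with $W$ in any way such that $X^\delta\to W$ locally uniformly in probability. If $\tau$ is fresh and $\tau^\delta\to\tau$ in probability, then
\[
\dF\big(\LE(X^\delta[0,\tau^\delta]),\Lambda_\tau\big)\longrightarrow0\quad\text{in probability}.
\]
If $X^\delta$ is simple random walk on $\delta\Z^d$ and $\tau^\delta,\tau$ are the exit times of a bounded Lipschitz domain $D\ni0$, there are $c,C>0$ and a coupling in which this distance exceeds $\delta^c$ with probability at most $C\delta^c$.
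\end{theorem}

After a linear change of coordinates, the first assertion covers every symmetric irreducible finite-range walk on $\Z^d$. By the quenched invariance principle \cite{SiSz}, it also covers almost every i.i.d.\ uniformly elliptic conductance environment.

\begin{corollary}\label{cor:ident}
If $D\subset\R^3$ is a bounded Lipschitz domain containing $0$, the law $\mathfrak m$ of \cite{CLS} is the law of the trace of $\Lambda_{\tau_D}$. If $D\subset\R^2$ is a bounded simply connected domain containing $0$, then in the joint limit of simple random walk and its loop-erasure \cite{BS26}, the $\mathrm{SLE}_2$ curve is almost surely $\Lambda_{\tau_D}$.
\end{corollary}

\begin{remark}[What is not proved]
Uniqueness in Theorem~\ref{thm:main} is among adapted processes, as in pathwise uniqueness for stochastic differential equations. We do not prove that $\Lambda_\tau$ is the only curve with increasing last-visit times when curves that anticipate $W$ are allowed. We also do not treat the natural parametrization or the loop-catchers of \cite{Cai26,CLS}.
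\end{remark}

\subsection*{Proof architecture}
We compare LERW with either an $a$-erasure or a loop-erasure process of $W$. To do so, we restart the discrete erasure near successive points of the Brownian curve and show that consecutive restarts merge quickly.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.4em]
\item \emph{An exact identity.} Two restarts are branches of the last-exit tree of the walk. The tree path between their starting points has the same weight as the loop-erasure of the walk between them (Proposition~\ref{prop:tree}). This is in the spirit of the reverse Aldous--Broder algorithm \cite{HLT} and of Fomin's identity \cite{Fomin}.
\item \emph{A polynomial gain.} A walk that returns near its starting point is unlikely to have a large loop-erasure, even when it is conditioned to avoid the earlier part of the Brownian curve (Proposition~\ref{prop:gain}). In three dimensions this needs a hittability estimate of the kind found in \cite{Kozma,SS18}. We derive it from a symmetry idea of Lyons--Peres--Schramm \cite{LPS}.
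\item \emph{Counting returns.} The number of such returns is smaller than the inverse of the gain (Lemma~\ref{lem:count}). A quasi-loop estimate, modelled on \cite{Schramm,Kozma}, prevents the small discrepancies from adding up.
\end{enumerate}

\section{Preliminaries}

This section collects standard estimates, puts the three kinds of erasure in one framework, and constructs the coupling used for the comparison.

\subsection{Notation and conventions}
Balls are closed, and $S^{+r}$ is the closed $r$-neighbourhood of $S$. Discrete paths are interpolated linearly when viewed as curves. The space of curves is complete and separable under $\dF$. The letter $X$ denotes the walk on an $L$-network, with generator $\mathcal L$. The letter $Y$ denotes either $X$ or $W$, with $\delta=0$ in the second case. Constants may depend on $d$, $L$ and fixed exponents, but never on $\delta$ or on the erasure considered.

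Let $T$ be an exponential time of mean one. For small $\eps\ge\delta$, put $\ell=\log(1/\eps)$ and $\be=\eps\ell^2$. The set $\M$ of \emph{marks} consists of $0$, $T$, and the points in $(0,T)$ of a Poisson process of rate $\eps^{-2}$. Both $T$ and this process are independent of everything else, and $\E|\M|^4\le C\eps^{-8}$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\eps^{100})$.

For fixed $h\ge\eps^2$ and $R\in[\eps,1]$, the following hold w.o.p.\ and are used without comment. We have $T\le\ell^2$. Up to time $\ell^2$, the oscillations of $W$ and $X$ on intervals of length $h$ are at most $\ell\sqrt h$ and $\ell^2\sqrt h$, respectively. The oscillation of $W$ between consecutive marks is at most $\be$. Every ball of radius $R$ contains $W_t$ for at most $\ell^4(R/\eps)^2$ marks $t$.

\subsection{Estimates for networks}
An $L$-network is roughly isometric to $\Z^d$, and holding loops can be added to make the total jump rate constant. Hence Gaussian heat-kernel bounds and the parabolic Harnack inequality hold with constants depending only on $d$ and $L$ \cite{Delmotte,Barlow}. We record their usual consequences. For $d=3$, let $\mathcal E(\mu)=\iint(|x-y|+\delta)^{-1}\mu(dx)\mu(dy)$, and let $\NCap$ be the associated capacity.

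\begin{fact}\label{fact}
Let $C\delta\le r\le1$.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=2.4em]
\item For $t\ge\delta^2$ we have $\PP^x(X_t=y)\le C\delta^dt^{-d/2}$ and $\PP^x(\sup_{v\le t}|X_v-x|>r)\le Ce^{-cr/\sqrt t}$. The heat kernel is H\"older continuous on the diffusive scale.
\item A nonnegative solution of $\mathcal Lf=f$ in $B(x,2r)$ varies by at most a constant factor on $B(x,r)$. The walk follows a given curve of length at most $Ar$ to within distance $r$, before time $T$, with probability at least $c(A)$.
\item Let $d=3$. The Green function is comparable to a multiple of the kernel of $\mathcal E$, and capacity is subadditive up to a constant. From distance $R$, the set $S$ is hit with probability at most $C\NCap(S)/R$. If $S\subset B(z,r)$, then from $B(z,r)$ it is hit before $T$ and before leaving $B(z,4r)$ with probability at least $c\NCap(S)/r$. By Cauchy--Schwarz against the equilibrium measure,
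\begin{equation}\label{eq:cs}
\Big(\int\PP^y(Y\text{ hits }S)\,\mu(dy)\Big)^2\le C\NCap(S)\,\mathcal E(\mu).
\end{equation}
For $\delta/r\le\theta\le1/2$, the $\theta r$-neighbourhood of a curve of length at most $100r$ has capacity at most $Cr/\log(1/\theta)$.
\item Let $d=2$. Let $S$ be a path of the network, or the set of vertices within $L\delta$ of a continuum (the continuum itself if $Y=W$). If $S$ joins $B(z,r)$ to $B(z,2r)^c$, then from $B(z,r)$ it is hit before $T$ and before leaving $B(z,4r)$ with probability at least $c$. Iteration over scales gives a power-law Beurling estimate.
\end{enumerate}
\end{fact}

\subsection{Stacks}
A \emph{stack} is one of the following families of curves $\sigma_t$, each with a driving process $Y$, a resolution $a$, and a set of nodes.
\begin{itemize}
\item $\sigma_t=\LE(X[0,t])$. Here $Y=X$, $a=0$, and the nodes are the vertices.
\item $\sigma_t=\Er_a(W[0,t])$. Here $Y=W$, and the nodes are the points $W_{v_0},\dots,W_{v_k}$.
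\item A loop-erasure process. Here $Y=W$, $a=0$, and every point is a node.
\end{itemize}
An initial segment $\eta$ is identified with its set of nodes. For stacks of $W$, the set $\eta^{+a}$ is connected.

For $t<t'$, the \emph{cut node} is the first node of $\sigma_t$ within distance $a$ of $Y[t,t']$. The definitions give, in all three cases,
\begin{equation}\label{eq:S}
\begin{gathered}
\sigma_t\text{ and }\sigma_{t'}\text{ agree up to and including the cut node,}\\
\text{and all later nodes of }\sigma_{t'}\text{ are within distance }a\text{ of }Y[t,t'].
\end{gathered}
\end{equation}
For a loop-erasure process we only use end times $t'$ that are deterministic or independent of $\sigma$ and $W$. By Fubini, \eqref{eq:S} then holds almost surely for all rational $t$, all marks $t$, and almost every $t$.

The \emph{release time} of a node $y$ of $\sigma_{t'}$ is $u(y)=\sup\{v\le t':|Y_v-y|\le a\}$. By \eqref{eq:S} for rational $t$, release times are nondecreasing along $\sigma_{t'}$.

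The next lemma allows us to move the end time.

\begin{lemma}\label{lem:end}
Let $t_0\le t\le t'$ and $\dist(Y[0,t_0],Y[t,t'])>2a$. The nodes of $\sigma_t$ released before $t_0$ form an initial segment of $\sigma_{t'}$. All other nodes of both curves lie in $Y[t_0,t']^{+a}$. In particular,
\[
\dF(\sigma_t,\sigma_{t'})\le\diam Y[t_0,t']+4a+2L\delta.
\]
\end{lemma}

\begin{proof}
A node released before $t_0$ is within $a$ of $Y[0,t_0]$, so it precedes the cut node. Now apply \eqref{eq:S}.
\end{proof}

\subsection{A non-anticipating coupling}
Call a coupling of $X$ and $W$ \emph{causal} if, for each $t$, the path $W[0,t]$ is a function of $X[0,t]$ and of auxiliary variables independent of $X$. Given a stack $\sigma$ of $W$, we always take it conditionally independent of $X$ and the auxiliary variables, given $W$. The conditional law of $\sigma_t$ given $W$ depends only on $W[0,t]$. Therefore
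\begin{equation}\label{eq:causal}
\text{given }X[0,t],\ W[0,t]\text{ and }\sigma_t,\text{ the future of }X\text{ is a walk started from }X_t.
\end{equation}

\begin{lemma}\label{lem:coupling}
If $X^\delta$ converges in law to $W$, there are causal couplings with $X^\delta\to W$ locally uniformly in probability. For simple random walk, one can arrange that $\sup_{t\le\log^2(1/\delta)}|X^\delta_t-W_t|\le\delta^{1/20}$ except with probability $C\delta^{1/20}$.
\end{lemma}

\begin{proof}
For a bounded Lipschitz functional $F$ of paths on $[0,h]$, put $f_\delta(x)=\E^xF(X^\delta-x)$. By Fact~\ref{fact}(a), these functions are asymptotically equicontinuous. The Markov property gives $\E[\varphi(X_1^\delta)f_\delta(X_1^\delta)]\to\E\varphi(W_1)\,\E F(W)$ for bounded continuous $\varphi$. Hence $f_\delta\to\E F(W)$ locally uniformly. Thus the increments of $X^\delta$ converge to Wiener measure locally uniformly in the starting point.

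Sample $W[0,h]$ independently. Build the increments of $W$ on $[(j+1)h,(j+2)h]$ from those of $X^\delta$ on $[jh,(j+1)h]$ and an independent variable, using a coupling with Wiener measure that is optimal for the Prokhorov distance given $X^\delta_{jh}$. Then $W$ is a Brownian motion and the coupling is causal. Let $\delta\to0$ and then $h\to0$. For simple random walk, Skorokhod embedding bounds the Prokhorov distance by $C\delta^{1/3}$, and we take $h=\delta^{1/6}$.
\end{proof}

\section{An identity for the last-exit tree}

In this section we compute the weight with which two restarts of the loop-erasure stay apart.

Let $U$ be a set of vertices, and put $\cc(x)=\sum_y\cc(x,y)$, summed over the whole network. For a path $\omega=(\omega_0,\dots,\omega_n)$, set
\[
\cc(\omega)=\prod_{i=1}^n\cc(\omega_{i-1},\omega_i),\qquad w(\omega)=\cc(\omega)\prod_{i=0}^n\frac1{1+\cc(\omega_i)}.
\]
Thus $w(\omega)$ is the probability that the jump chain of $X[0,T]$, started at $\omega_0$, is $\omega$. Let $g_U(p,q)$ be the total weight of paths from $p$ to $q$ in $U$. It is symmetric. The ratio $h_U(p,q)=g_U(p,q)/g_U(q,q)$ is the probability of hitting $q$ before $T$ and before leaving $U$. The product
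\[
F_U(\{s_1,\dots,s_k\})=\prod_{i=1}^kg_{U\setminus\{s_1,\dots,s_{i-1}\}}(s_i,s_i)
\]
does not depend on the ordering, and the paths in $U$ with loop-erasure $\gamma$ have total weight $\cc(\gamma)F_U(\gamma)$; see \cite[Chapter~9]{LL}.

In the \emph{last-exit tree} of a path $\omega$, each visited vertex other than the endpoint points to the vertex that follows its last visit. The branch from $\omega_i$ is $\LE(\omega_i,\dots,\omega_n)$. Write $Z_\omega(p,q)$ for the tree path from $p$ to $q$.

\begin{proposition}\label{prop:tree}
For every simple path $\zeta$ from $p$ to $q$ in $U$,
\[
\sum_{\omega,\omega'}w(\omega)w(\omega')\one\{Z_{\omega\oplus\omega'}(p,q)=\zeta\}=\sum_{\omega,\omega'}w(\omega)w(\omega')\one\{\LE(\omega)=\zeta\}.
\]
Here $\omega$ runs over paths in $U$ from $p$ to $q$, and $\omega'$ over all paths in $U$ starting at $q$.
\end{proposition}

\begin{proof}
Fix simple paths $\alpha$ from $p$ to $m$, $\beta$ from $q$ to $m$, and $\gamma$ starting at $m$, disjoint except at $m$. Put
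\[
\Xi_U=\cc(\alpha)\cc(\beta)\cc(\gamma)F_U(\alpha\cup\beta\cup\gamma).
\]
Call a path \emph{compatible} if it visits $p$ and $q$ and its branches from them are $\alpha\oplus\gamma$ and $\beta\oplus\gamma$. Let $p',q'$ be the second vertices of $\alpha,\beta$, when these exist. Deleting the first vertex of a leg gives
\[
\Xi_U=g_U(p,p)\cc(p,p')\,\Xi_{U\setminus p}=g_U(q,q)\cc(q,q')\,\Xi_{U\setminus q}.
\]

\emph{Step 1: compatible paths from $p$ have total weight $\Xi_Uh_U(m,q)$.}
We use induction on the sum of the lengths of $\alpha$ and $\beta$. If $q=m$, the only condition is that the loop-erasure be $\alpha\oplus\gamma$. If $p=m$, split the path at its first visit to $q$; the only condition is that the remainder have loop-erasure $\beta\oplus\gamma$. The formula holds in both cases.

Otherwise, split the path at the earlier of its last visits to $p$ and to $q$. If this is a visit to $p$, the remainder is a compatible path from $p'$ in $U\setminus p$. The contribution is $\Xi_Uh_{U\setminus p}(m,q)$. If it is a visit to $q$, the first part is an arbitrary path from $p$ to $q$, and the remainder is a compatible path from $q'$ in $U\setminus q$, with the roles of the legs exchanged. The contribution is
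\[
g_U(p,q)\cc(q,q')\,\Xi_{U\setminus q}\,h_{U\setminus q}(m,p)=\Xi_U\,h_{U\setminus q}(m,p)\,h_U(p,q).
\]
The two contributions add up to $\Xi_Uh_U(m,q)$, according to whether a walk from $m$ meets $q$ or $p$ first.

\emph{Step 2: pairs with $\omega\oplus\omega'$ compatible have total weight $\Xi_Ug_U(m,q)$.}
We use induction on the length of $\alpha$. If $p=m$, the only condition is $\LE(\omega')=\beta\oplus\gamma$, and the formula holds. Suppose $p\ne m$. If $\omega'$ avoids $p$, split $\omega$ at its last visit to $p$; this contributes $\Xi_Ug_{U\setminus p}(m,q)$. If $\omega'$ visits $p$, then $\omega$ is unconstrained and $\omega'$ is a compatible path from $q$. By Step~1 this contributes $\Xi_Uh_U(m,p)g_U(p,q)$. The sum is $\Xi_Ug_U(m,q)$.

\emph{Step 3: summing over the common part.}
Fix $\zeta$, the concatenation of $\alpha$ with the reversal of $\beta$. Sum over $m\in\zeta$ and over $\gamma$. By symmetry of $\cc$ and $g_U$, the result is
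\[
\cc(\zeta)F_U(\zeta)\sum_{m\in\zeta}g_U(q,m)\Big(1+\sum_{y,z\in U\setminus\zeta}\cc(m,y)g_{U\setminus\zeta}(y,z)\Big).
\]
The sum over $m$ equals $\sum_{\omega'}w(\omega')$, by decomposing $\omega'$ at its last visit to $\zeta$. This is the right-hand side of the proposition.
\end{proof}

\section{Hittability of stacks}

This section shows that an independent walk started near a stack is likely to hit it. In the plane this follows from connectedness, so the work is in three dimensions. Given a centre $x$ and radii $r_j=K^jr_0$, write
\[
\A_j=\{y:r_j\le|y-x|\le4r_j\},\qquad 1\le j\le n.
\]

\begin{proposition}\label{prop:hit}
Let $d=3$. There is $K\ge100$ such that for every $M$ there is $\kappa>0$ with the following property. Let $\sigma$ be a stack, fix $x$, and assume $(a+\delta)/\kappa\le r_0$ and $r_n\le1$. Except with probability $Ce^{-Mn}$, there are at least $9n/10$ indices $j$ such that, for every end time, every initial segment $\eta$ of the stack that crosses $\A_j$ satisfies
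\[
\NCap(\eta^{+a}\cap\A_j)\ge\kappa r_j.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: counting visits.}
A \emph{visit} at level $j$ begins when $Y$ enters the shell $\{2r_j\le|y-x|\le3r_j\}$ and ends when it next leaves $\A_j$. Visits are disjoint in time. Let $j_1,j_2,\dots$ be their levels.

From the start of a visit, the next level is one lower with probability at most $C/K$. With probability at least $c_*$, independent of $K$, the next level is higher or there is no further visit. For large $K$, the conditional expectation of $2^{j_k-j_{k+1}}$, set to zero if there is no further visit, is therefore at most $1-c_*/4$. So there are $k$ or more visits with probability at most $2^n(1-c_*/4)^{k-1}$.

Choose $m_0$ so that there are at most $m_0n$ visits except with probability $Ce^{-Mn}$. Then all but $n/20$ levels have at most $m=20m_0$ visits.

\emph{Step 2: regular visits.}
Consider a visit at level $j$, and write $r=r_j$. For a time $t$ in this visit, let $y_t$ be the first node of $\sigma_t$ that the rest of the visit approaches within distance $a$. Let $\pi_t(y)$ be the conditional probability, given the past at time $t$, that $y_t$ is at or before $y$. Since $\pi_t$ is the conditional distribution function of $y_t$,
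\[
\PP\big(\pi_t(y_t)\le\kappa_0\mid\text{past at time }t\big)\le\kappa_0\qquad(\kappa_0>0).
\]
Call $t$ \emph{bad} if $\pi_t(y_t)\le\kappa_0$. Call the visit \emph{regular} if
\begin{itemize}
\item its bad times have Lebesgue measure at most $\sqrt{\kappa_0}\,r^2$;
\item its occupation measure has energy at most $r^3/\kappa_0$;
\item every subinterval on which $Y$ moves by $r/(4m)$ has length at least $2\sqrt{\kappa_0}\,r^2$.
\end{itemize}
The expected duration is at most $Cr^2$, and the expected energy is at most $Cr^3$. By Markov's inequality and Fact~\ref{fact}(a), the conditional probability of an irregular visit is at most $q$, where $q\to0$ as $\kappa_0\to0$. Regularity is determined at the end of the visit. Hence more than $n/20$ of the first $m_0n$ visits are irregular with probability at most $2^{m_0n}q^{n/20}$. Fix $\kappa_0$ so that this is at most $e^{-Mn}$.

We are left with at least $9n/10$ levels that have at most $m$ visits, all regular.

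\emph{Step 3: capacity at such a level.}
Let $\eta$ be an initial segment of $\sigma_{t'}$ crossing $\A_j$. It has a subcurve crossing $\{2.1r\le|y-x|\le2.9r\}$ and staying in this shell. The release times of its nodes are monotone, and each lies in a visit at level $j$. So there are nodes $y$ before $z$ on $\eta$, released during the same visit, with $|y-z|\ge r/(2m)$. By regularity, the times in $(u(y),u(z))$ that are not bad have measure at least $\sqrt{\kappa_0}\,r^2$.

Let $t$ be such a time. Since $u(z)>t$, the cut node for $(t,t')$ is at or before $z$. Its release time is thus at most $u(z)$, so the rest of the visit approaches it within $a$. It follows that $y_t$ is at or before this cut node. By \eqref{eq:S}, the part of $\sigma_t$ up to $y_t$ is contained in $\eta$. Since $t$ is not bad,
\[
\PP^{Y_t}\big(\text{an independent copy of }Y\text{ hits }\eta^{+a}\cap\A_j\big)>\kappa_0.
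\]
Apply \eqref{eq:cs} to the occupation measure of these times. It gives $\NCap(\eta^{+a}\cap\A_j)\ge c\kappa_0^4r$.
\end{proof}

For stacks of $W$ we only need the following consequence.

\begin{corollary}\label{cor:hit}
Let $d\in\{2,3\}$ and $0<\alpha_1<\alpha_2<1$. There is $c>0$ such that, for every stack of $W$ with $a\le\eps$, the following holds w.o.p. Let $t\le\ell^2$ be a mark or a point of a given deterministic grid. Let $\eta$ be an initial segment of $\sigma_t$ of diameter at least $\eps^{\alpha_1}$, and let $\dist(y,\eta)\le\eps^{\alpha_2}$. Then an independent Brownian motion from $y$ leaves $B(y,\eps^{\alpha_1})$ without meeting $\eta^{+a}$ with probability at most $\eps^c$.
\end{corollary}

\begin{proof}
For $d=2$ this is Fact~\ref{fact}(d). For $d=3$, apply Proposition~\ref{prop:hit} at every centre $x\in\eps\Z^3\cap B(0,1/\eps)$, with radii between $10\eps^{\alpha_2}$ and $\eps^{\alpha_1}/100$. Here $n\asymp\ell$, so a large $M$ absorbs the union bound. For the centre nearest to $y$, the segment $\eta$ crosses every annulus. By Fact~\ref{fact}(c), each of $9n/10$ scales gives the Brownian motion a chance $c\kappa$ of meeting $\eta^{+a}$.
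\end{proof}

\section{Coalescence of nearby branches}

We now prove the polynomial gain. It holds for any non-anticipating family of obstacles of the following form.

For each $t$, let $\Gamma_t$ be a random set such that, given $X[0,t]$ and $\Gamma_t$, the future of $X$ is a walk from $X_t$. Assume that $\Gamma_t$ is either empty or a continuum with
\begin{equation}\label{eq:obst}
\Gamma_t\subset X[0,t]^{+3\eps},\qquad \Gamma_t\cap B(X_t,7\be)=\varnothing,\qquad \Gamma_t\cap B(X_t,11\be)\ne\varnothing.
\end{equation}
Let $A_t$ be the set of vertices within $L\delta$ of $\Gamma_t$, and put
\[
I_X=\{t\in\M:X[t,T]\cap A_t=\varnothing\}.
\]
A \emph{return} is a pair of marks $t<t'$ with $t\in I_X$ and $|X_{t'}-X_t|\le4\be$. Fix $s\in[\eps^{1/4},1]$. Let $N_X$ be the number of returns for which $X[t,t']$ leaves $B(X_t,s)$. Let $N_Z$ be the number of returns for which the path from $X_t$ to $X_{t'}$ in the last-exit tree of $X[0,T]$ leaves $B(X_t,s)$.

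\begin{proposition}\label{prop:gain}
There is $c_0\in(0,1)$, depending only on $d$ and $L$, such that
\[
\E N_Z\le C\eps^{c_0}s^{-2}\,\E N_X+C\eps.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: replacing the tree path.}
Let $N_{\LE}$ count the returns for which $\LE(X[t,t'])$ leaves $B(X_t,s)$. Then $\E N_Z=\E N_{\LE}$. Indeed, the two paths coincide when $t'=T$. For the other $t'$, condition on the past at a mark $t<T$. By the Mecke formula, a pair of jump chains $(\omega,\omega')$ for $X[t,t']$ and $X[t',T]$ receives weight $\eps^{-2}w(\omega)w(\omega')$. Apply Proposition~\ref{prop:tree} with $U$ the complement of $A_t$.

\emph{Step 2: stopping times.}
Fix a mark $t<T$, and write $x=X_t$, $\Gamma=\Gamma_t$ and $B_*=B(x,4\be)$. After time $t$, let $R_1<S_1<R_2<\cdots$ be the successive exits from $B(x,s)$ and entrances into $B(x,s/2)$. W.o.p., for all marks $t$, at most $i_*=\ell^7s^{-2}$ of the $S_i$ precede $T$.

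Let $\xi_i$ be $\LE(X[t,S_i])$ stopped at its first vertex outside $B(x,s)$. Call $i$ \emph{live} if this vertex exists and is visited during $[R_i,S_i]$. Both $\xi_i$ and liveness are determined at time $S_i$.

Suppose $(t,t')$ is counted in $N_{\LE}$. Let $v$ be the first vertex of $\LE(X[t,t'])$ outside $B(x,s)$. Its last visit before $t'$ lies in some $[R_i,S_i]$ with $S_i<t'$. Then
\begin{equation}\label{eq:live}
i\text{ is live, and }X[S_i,t']\text{ avoids }\xi_i.
\end{equation}

\emph{Step 3: places from which $\xi_i$ can be reached.}
Take annuli $\A_1,\dots,\A_n$ around $x$, with $r_0=\eps^{1/2}$ and $n$ maximal subject to $r_n\le\eps^{1/3}$. Thus $n\asymp\ell$. Let $\theta,c_1>0$ be small constants.

Call $z\in\A_j$ \emph{exposed} if, from every vertex of $B(z,\theta r_j/8)$, the walk hits $\xi_i$ with probability at least $c_1$ before leaving $B(z,\theta r_j/2)$ and before an independent exponential time of mean one. Let $O_j$ be the set of vertices joined to an exposed point by a curve in $\A_j$ of length at most $100r_j$ that stays at distance at least $\theta r_j$ from $\Gamma$. These sets are determined at time $S_i$.

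\begin{claim}\label{clm}
The constants $\theta,c_1$ can be chosen so that w.o.p.\ the following holds for every $t\in I_X$ and every live $i\le i_*$. If $X[S_i,T]$ enters $B_*$, then between $S_i$ and its first entrance it visits $O_j$ for at least $n/2$ indices $j$.
\end{claim}

We postpone the proof of the claim.

\emph{Step 4: a Doob transform.}
Let $\Theta_{t,i}$ be $\one\{t\in I_X\}$ times the number of marks $t'>S_i$ with $X_{t'}\in B_*$. Put
\[
f(y)=\E^y\big[\one\{X[0,T]\cap A_t=\varnothing\}\,\#\{t'\in\M\setminus\{0\}:X_{t'}\in B_*\}\big],
\]
where $A_t$ and $B_*$ are held fixed. Then $\mathcal Lf=f$ outside $A_t\cup B_*$. Condition on the past at $S_i$ and weight the future by $\Theta_{t,i}$. Until it enters $B_*$, the walk is then the Doob transform by $f$ of the walk killed at rate one and on $A_t$.

Start this process from $y\in O_j$. By the Harnack inequality, $f$ is comparable to $f(y)$ on the $\theta r_j/2$-neighbourhood of the curve attached to $y$. By Fact~\ref{fact}(b) and exposure, the process therefore hits $\xi_i$ before leaving this neighbourhood with probability at least some $c_2>0$. The neighbourhoods for different $j$ are disjoint. So the weighted probability of visiting $n/2$ of the sets $O_j$ before $B_*$ without hitting $\xi_i$ is at most $(1-c_2)^{n/2-1}\le C\eps^{2c_0}$, for a suitable $c_0\in(0,1)$.

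Combine this with \eqref{eq:live} and Claim~\ref{clm}. The exceptional events contribute at most $C\eps$, because $N_{\LE}\le|\M|^2$. Hence
\[
\E N_{\LE}\le C\eps^{2c_0}\sum_{i\le i_*}\E\sum_{t\in\M}\Theta_{t,i}+C\eps\le C\eps^{2c_0}i_*\,\E N_X+C\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm} for $d=3$]
Apply Proposition~\ref{prop:hit} to the walk after time $t$, with centre $x$ and large $M$. W.o.p., for all marks $t$ and live $i$, we have $\NCap(\xi_i\cap\A_j)\ge\kappa r_j$ for $9n/10$ indices $j$. For such $j$, subadditivity gives $z_j\in\A_j$ with
\[
\NCap\big(\xi_i\cap B(z_j,\theta r_j/8)\big)\ge c\kappa\theta^3r_j.
\]
This point is exposed once $c_1=c_1(\kappa,\theta)$ is small. Join it to the first vertex of $\A_j$ visited after $S_i$, by a curve in $\A_j$ of length at most $100r_j$. These curves are functions of the walk after time $t$. It suffices to show that w.o.p.\ $\Gamma$ comes within $\theta r_j$ of at most $n/10$ of them.

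First let the centre and the curves be deterministic, and let $\mathcal T_j$ be their $2\theta r_j$-neighbourhoods. Put $q=C/\log(1/\theta)$. By Fact~\ref{fact}(c), a walk from $\mathcal T_j$ hits $\mathcal T_k$, $k\ne j$, with probability at most
\[
q\min(1,K^{k-j})\le q\,2^{k-j}\,2^{-|k-j|}.
\]
Sum over the order in which the sets are first hit; the factors $2^{k-j}$ telescope. A walk from any starting point thus hits $m$ of the sets with probability at most $n2^n(3q)^{m-1}$. For $m=\lceil n/10\rceil$ and small $\theta$, this is at most $C\eps^{200}$.

Now fix a deterministic $t\le\ell^2$ and an index $i$. If $t\le\eps^2$, the obstacle lies within $\eps^{3/4}$ of $x$, and there is nothing to prove. Otherwise it lies within $\eps^{3/4}$ of $P=X[0,t-\eps^2]$, by \eqref{eq:obst} and the oscillation bound. Given $P$, the point $X_t$ equals any given vertex with probability at most $C\delta^3\eps^{-3}$. We may assume that it is one of the $C\delta^{-3}\eps^{-3}$ vertices of $B(0,1/\eps)$. At the cost of a factor $C\eps^{-6}$, we may therefore take the walk after $t$ to be independent of $P$. The deterministic bound now applies to $P$. Sum over $i\le i_*$, and integrate over $t$ against the intensity of the marks.
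\end{proof}

\begin{proof}[Proof of Claim~\ref{clm} for $d=2$]
Call $j$ \emph{grazed} if $X[t,T]$ comes within $3\theta r_j$ of $\Gamma\cap\A_j$. In that case $\Gamma$ has diameter at least $r_j/2$, by \eqref{eq:obst}. By Fact~\ref{fact}(d), the walk then moves a further distance $r_j/4$ without hitting $A_t$ with probability at most $C\theta^c$. So the probability that $t\in I_X$ and $n/2$ indices are grazed is at most $(C\theta^c)^{n/2-1}$. For small $\theta$, this survives the union bound over marks.

Let $t\in I_X$, and let $j$ be an index that is not grazed. The interpolated walk $X[t,T]$ avoids the set
\[
\Gamma'=\Gamma\cup(\Gamma\cap\A_j)^{+2\theta r_j},
\]
which is compact and connected. Form a closed curve from four pieces: $\xi_i$; the walk from a visit to the endpoint of $\xi_i$ during $[R_i,S_i]$ until $S_i$; the walk from $S_i$ until it enters $B_*$; and a segment in $B_*$ back to $x$. This curve avoids $\Gamma'$, so its winding number is constant on $\Gamma'$.

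Let $\mathcal C$ be the circle of radius $2r_j$ around $x$. The signed number of crossings of the closed curve through any component of $\mathcal C\setminus\Gamma'$ is zero. Indeed, it is the difference of the winding numbers at the two ends of that arc, and it also vanishes if the component is the whole circle. The first piece has total signed crossing number one with $\mathcal C$, so it has nonzero crossing number with some component. The second and fourth pieces miss $\mathcal C$. Hence the third piece meets the same component.

This arc stays at distance $2\theta r_j$ from $\Gamma$. Its points on $\xi_i$ are exposed for small $c_1$, by Fact~\ref{fact}(d). So a vertex of the third piece belongs to $O_j$.
\end{proof}

\section{Comparison of a Brownian stack with LERW}

Throughout this section, $\sigma$ is a stack of $W$ with resolution $a\le\eps$. We first exclude near returns of $W$ to old parts of $\sigma_T$.

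\begin{lemma}\label{lem:quasi}
For $\alpha\in(0,1)$ there is $\alpha'\in(0,\alpha)$ such that, with probability at least $1-C\eps^{\alpha'}$, the following holds. If $y$ precedes $z$ among the nodes of $\sigma_T$ and $|y-z|\ge\eps^{\alpha'}$, then
\[
\dist\big(y,W[u(z),T]\big)>3\eps^\alpha.
\]
\end{lemma}

\begin{proof}
Take $c$ from Corollary~\ref{cor:hit} with exponents $\alpha/2$ and $3\alpha/4$. Put $\alpha'=\min(c,\alpha)/10$ and $\rho=\eps^{\alpha'}$. Use a time grid of spacing $(\rho/100\ell)^2$. For grid times $g<g'$, let $\eta(g,g')$ be $\sigma_{g'}$ up to the cut node for $(g,g')$. It is determined at time $g'$.

Suppose $y,z$ violate the conclusion. Let $y_1,y_2$ be the first nodes after $y$ at distance at least $\rho/4$ and $\rho/2$ from $y$. By the oscillation bound, there are grid times $g\in(u(y_1),u(y_2))$ and $g'\in(u(y_2),u(z))$. By \eqref{eq:S}, the segment $\eta=\eta(g,g')$ contains $y$ and $y_1$ and ends no later than $y_2$. Thus $\diam\eta\ge\rho/4$, while $W[g',T]$ comes within $3\eps^\alpha$ of $\eta$ and avoids $\eta^{+a}$.

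Fix $g,g'$, and apply the Markov property at the first such approach. Afterwards, either $W$ moves by $\eps^{\alpha/2}$ without meeting $\eta^{+a}$, or $T$ occurs before it has moved that far. The probability is at most $\eps^c+C\eps^\alpha$. There are at most $C\ell^8\rho^{-4}$ pairs $(g,g')$.
\end{proof}

For $t\ge0$, let $\eta_t$ be $\sigma_t$ up to and including its first node in $B(W_t,10\be)$. If that node is the origin, put $\eta_t=\varnothing$. Define
\[
I=\{t\in\M:\dist(\eta_t,W[t,T])>a\}.
\]
For $s\in[\eps^{1/4},1]$, let $N_W$ count the pairs of marks $t<t'$ with $t\in I$, $|W_{t'}-W_t|\le5\be$ and $\diam W[t,t']\ge s/2$. The next lemma says that this number is not much larger than $s^{-2}$.

\begin{lemma}\label{lem:count}
For fixed $\chi\in(0,1/2)$, w.o.p.\ $N_W\le s^{-2}\eps^{-4\chi}$.
\end{lemma}

\begin{proof}
We first show that w.o.p., for every mark $t$,
\begin{equation}\label{eq:near}
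\begin{gathered}
W\text{ is within }15\be\text{ of }\eta_t\cup\{0\}\text{ at no more than }\eps^{-3\chi}\text{ marks}\\
\text{between }t\text{ and its first subsequent visit to }\eta_t^{+a}.
\end{gathered}
\end{equation}
If $\diam\eta_t<\eps^{1-\chi}$, this follows from the bound on the number of marks in a ball. Otherwise, start a trial whenever $W$ comes within $15\be$ of $\eta_t$, and end it when $W$ has moved by $\eps^{1-\chi}$. By Corollary~\ref{cor:hit}, each trial meets $\eta_t^{+a}$ with conditional probability at least $1/2$. So at most $\ell^2$ trials are needed, and each contains at most $\ell^4\eps^{-2\chi}$ marks.

For each pair counted in $N_W$, the interval $[t,t']$ contains a point $g$ of the grid of spacing $(s/4\ell)^2$. Fix $g$. By \eqref{eq:S}, the segments $\eta_t$ with $t\in I$ are initial segments of $\sigma_T$, so they are nested. Among $t\in I$ with $t\le g$, choose $t^*$ with the longest segment. For all these $t$, the point $W_t$ is within $10\be$ of $\eta_{t^*}\cup\{0\}$.

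Since $t^*\in I$, \eqref{eq:near} leaves at most $\eps^{-3\chi}$ choices for $t'\ge g$. Each is paired with at most $C\ell^8$ marks $t$. There are at most $C\ell^4s^{-2}$ grid points, and the lemma follows.
\end{proof}

We can now compare the two erasures.

\begin{proposition}\label{prop:compare}
There is $c\in(0,1)$, depending only on $d$ and $L$, with the following property. Let $X$ and $W$ be causally coupled, and let $L\delta\le b\le\eps$. Let $p$ be the probability that
\begin{equation}\label{eq:err}
\sup_{t\le T}|X_t-W_t|>b,\quad\text{or}\quad a<\dist(\eta_t,W[t,T])\le a+3b\ \text{ for some }t\in\M.
\end{equation}
Then
\[
\PP\big(\dF(\sigma_T,\LE(X[0,T]))>\eps^c\big)\le C\eps^c+C\eps^{-4}\sqrt p.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: all returns coalesce.}
Put $\Gamma_t=\eta_t^{+(a+b)}$ if $|X-W|\le b$ on $[0,t]$, and $\Gamma_t=\varnothing$ otherwise. By \eqref{eq:causal}, Proposition~\ref{prop:gain} applies. Off the event \eqref{eq:err}, we have $I_X=I$ and $N_X\le N_W$. Take $\chi=c_0/16$ and $s=\eps^{\chi}$. Lemma~\ref{lem:count} and Cauchy--Schwarz give
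\[
\E N_Z\le C\eps^{c_0}s^{-4}\eps^{-4\chi}+C\eps^{-4}\sqrt p+C\eps\le C\eps^{c_0/2}+C\eps^{-4}\sqrt p.
\]
From now on, assume that $N_Z=0$, that \eqref{eq:err} fails, and that the conclusion of Lemma~\ref{lem:quasi} holds with $\alpha=\chi$. Write $\rho=\eps^{\alpha'}\ge s$.

\emph{Step 2: a chain of returns along $\sigma_T$.}
For a node $y$ of $\sigma_T$, let $t(y)$ be the first mark after $u(y)$, or $T$ if $u(y)=T$. Then $|W_{t(y)}-y|\le\be+a$.

We have $t(y)\in I$. This is clear if $t(y)=T$. Otherwise $y$ precedes the cut node for $(t(y),T)$, and $\eta_{t(y)}$ ends no later than $y$.

List $0$ and the distinct values of $t(y)$ as $0=t_0<\dots<t_k=T$. Choose nodes $y_i$ with $t(y_i)=t_i$ for $i\ge1$, and let $y_0=0$. Monotonicity of release times divides $\sigma_T$ into consecutive pieces, the $i$th of which lies within $2\be$ of $W_{t_i}$. Also $|W_{t_{i+1}}-W_{t_i}|\le3\be$, so each $(t_i,t_{i+1})$ is a return. Since $N_Z=0$, the tree path $Z_i$ from $X_{t_i}$ to $X_{t_{i+1}}$ lies in $B(X_{t_i},s)$.

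\emph{Step 3: the discrepancies do not accumulate.}
Let $\beta_i=\LE(X[t_i,T])$ be the branch from $X_{t_i}$. Let $m_i$ be the first vertex of $\beta_0$ that belongs to all of $\beta_0,\dots,\beta_i$. These vertices advance along $\beta_0$ from $m_0=X_0$ to $m_k=X_T$. If $m_{i+1}\ne m_i$, the part of $\beta_0$ between them is a part of $\beta_i$ ending where $\beta_i$ meets $\beta_{i+1}$. It is therefore contained in $Z_i\subset B(X_{t_i},s)$.

Fix $i\ge1$. Let $j<i$ be the last index with $m_{j+1}\ne m_j$, or $j=0$ if there is none. Then $m_i\in B(X_{t_j},s)$. Moreover $m_i\in\beta_i$ is visited by $X[t_i,T]$. So $W[u(y_i),T]$ comes within $3s$ of $y_j$, and Lemma~\ref{lem:quasi} gives $|y_i-y_j|<\rho$.

Thus the part of $\beta_0$ from $m_i$ to $m_{i+1}$, possibly a single point, lies within $C\rho$ of $W_{t_i}$ for every $i$. Matching these parts with the pieces from Step~2 gives $\dF(\sigma_T,\beta_0)\le C\rho$.
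\end{proof}

\section{Construction, uniqueness and universality}

We deduce the main results, first at the exponential time $T$ and then at fresh times.

\subsection{Convergence of the algorithm and uniqueness}
Fix $\eps$ and two stacks $\sigma,\sigma'$ of $W$ with resolutions at most $\eps$. Couple $W$ with simple random walk by Lemma~\ref{lem:coupling}. For either stack, the probability $p$ of \eqref{eq:err} tends to zero as $\delta\to0$ and then $b\to0$, since there are finitely many marks. Proposition~\ref{prop:compare} gives
\[
\PP\big(\dF(\sigma_T,\sigma'_T)>2\eps^c\big)\le C\eps^c.
\]
Hence $\Er_a(W[0,T])$ converges in probability to a curve $\Lambda_T$, and
\begin{equation}\label{eq:rate}
\PP\big(\dF(\Er_a(W[0,T]),\Lambda_T)>3a^c\big)\le Ca^c.
\end{equation}
Moreover, every loop-erasure process satisfies $\sigma_T=\Lambda_T$ almost surely.

To change the end time, we use the independence of $T$. Suppose that on an event $\mathcal H$, not involving $T$, a family of events $\mathcal B_t$ occurs for almost every $t$ in some interval of length $h$ contained in $[0,R]$. Then
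\begin{equation}\label{eq:transfer}
\PP(\mathcal H)\le h^{-1}e^R\,\PP(\mathcal B_T).
\end{equation}

Let $\tau$ be fresh, and let $r>0$. By continuity and freshness, there are deterministic $h,R,a_0>0$ such that, with probability at least $1-r$, we have $2h<\tau<R$ and there is $t_0<\tau-2h$ with
\begin{equation}\label{eq:fresh}
\diam W[t_0,\tau+h]\le r,\qquad \dist\big(W[0,t_0],W[\tau-2h,\tau+h]\big)>3a_0.
\end{equation}
On this event, Lemma~\ref{lem:end} shows that moving the end time within $[\tau-2h,\tau+h]$ changes a stack of resolution $a\le a_0$ by at most $r+4a$.

Together with \eqref{eq:transfer}, this shows that $\Er_a(W[0,\tau])$ is Cauchy in probability. Its limit $\Lambda_\tau$ is a function of $W[0,\tau]$. For deterministic $\tau=t$, the same argument gives $\sigma_t=\Lambda_t$ almost surely for every loop-erasure process $\sigma$. As a limit in probability of jointly measurable adapted processes, $(\Lambda_t)$ has a jointly measurable version adapted to the completed Brownian filtration. It commutes with Brownian scaling, because the family $(\Er_a)$ does.

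\subsection{The limit is a loop-erasure process}
\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Take $a=\eps=2^{-k}$. By Borel--Cantelli, almost surely for all large $k$, the distance in \eqref{eq:rate} is at most $3a^c$, and the conclusion of Lemma~\ref{lem:quasi} holds for the $a$-erasure with $\alpha=c/2$.

Choose parametrizations $\gamma$ of $\Lambda_T$ and $\gamma_a$ of $\Er_a(W[0,T])$ on $[0,1]$ with $|\gamma_a-\gamma|\le4a^c$. Clearly $\gamma\subset W[0,T]$. Let $u_a(v)$ be the release time of the last node that $\gamma_a$ has reached at parameter $v$. Let $u_0(y)$ be the time of the last visit of $W[0,T]$ to $y$. If $v_1<v_2$ and $\gamma(v_1)\ne\gamma(v_2)$, then Lemma~\ref{lem:quasi}, applied to the two corresponding nodes, gives
\begin{equation}\label{eq:order}
u_0(\gamma(v_1))<u_a(v_2)\qquad\text{for all large }k.
\end{equation}
At every limit point of $u_a(v_2)$, the path $W$ is at $\gamma(v_2)$. Hence $u_0(\gamma(v_1))<u_0(\gamma(v_2))$. So last-visit times increase strictly along $\Lambda_T$. In particular, $\Lambda_T$ is simple.

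Fix $q\in(0,1)$ and put $t=qT$. Pass to a subsequence along which $\Er_a(W[0,t])\to\Lambda_t$ almost surely. Then pass to a random subsequence along which the parameter of the cut node for $(t,T)$ converges to some $v$. By \eqref{eq:S}, $\gamma[0,v]$ is an initial segment of $\Lambda_t$, and $\gamma[v,1]\subset W[t,T]$.

If $v_1<v$ and $\gamma(v_1)\ne\gamma(v)$, choose $v_2\in(v_1,v)$ with $\gamma(v_2)\ne\gamma(v_1)$. Eventually $u_a(v_2)<t$, so \eqref{eq:order} gives $\gamma(v_1)\notin W[t,T]$. This proves \eqref{eq:rule} for the pair $(qT,T)$. By scaling, it holds for every deterministic pair.

Finally, let $\tau$ be fresh, and let $a\to0$ in Lemma~\ref{lem:end} on the event \eqref{eq:fresh}. For almost every $t\in[\tau-h,\tau]$, the curves $\Lambda_t$ and $\Lambda_\tau$ share an initial segment that is not visited during $[t,\tau]$. The rest of $\Lambda_\tau$ lies within $r$ of $W_\tau$. Letting $r\to0$ transfers the monotonicity of last-visit times, and hence simplicity, to $\Lambda_\tau$.
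\end{proof}

\subsection{Random walks}
\begin{proof}[Proof of Theorem~\ref{thm:univ}]
\emph{Step 1: convergence.}
Use the causal couplings of Lemma~\ref{lem:coupling}, and apply Proposition~\ref{prop:compare} to the $\eps$-erasure. Let $\delta\to0$, then $b\to0$, then $\eps\to0$. With \eqref{eq:rate}, this gives convergence in law:
\[
\big(X^\delta,T,\LE(X^\delta[0,T])\big)\Longrightarrow(W,T,\Lambda_T).
\]
Let $F$ be a bounded Lipschitz function of a curve. Approximate $F(\Lambda_T)$ in $L^1$ by a bounded continuous function $\varphi(W,T)$. The joint convergence shows that $F(\LE(X^\delta[0,T]))$ is asymptotically as close to $\varphi(X^\delta,T)$, and this statement does not involve a coupling. Hence $F(\LE(X^\delta[0,T]))\to F(\Lambda_T)$ in probability in every coupling with $X^\delta\to W$.

Taking for $F$ the truncated distances to a dense sequence of curves gives $\LE(X^\delta[0,T])\to\Lambda_T$ in probability. To replace $T$ by $\tau^\delta$ and $\tau$, use Lemma~\ref{lem:end} for both $X^\delta$ and $W$ on the event \eqref{eq:fresh}, and apply \eqref{eq:transfer} to the interval $[\tau-2h,\tau-h]$.

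\emph{Step 2: the rate at time $T$.}
For simple random walk, take $b=\delta^{1/20}$ and $a=\eps=b^{1/40}$. Start Brownian motion within $3b$ of a ball of radius $\eps$. It hits the ball before $T$ and before moving by $\sqrt{b\eps}$, except with probability $C\sqrt{b/\eps}$. Summing over marks gives
\[
p\le Cb+C\eps^{-2}\sqrt{b/\eps}\le C\eps^{17}.
\]
Proposition~\ref{prop:compare} and \eqref{eq:rate} yield a constant $c_3>0$ with
\begin{equation}\label{eq:rateT}
\PP\big(\dF(\LE(X^\delta[0,T]),\Lambda_T)>\delta^{c_3}\big)\le C\delta^{c_3}.
\end{equation}

\emph{Step 3: the rate at the exit time.}
Put $r=\delta^{c_4}$, with $c_4=\min(c_3,1/20)/10$. Let $t_0$ and $t_1$ be the first times at which $W$ is within $r$ and $r^4$ of $\partial D$, respectively. Let $t_2$ be the first time at which $W$ is at distance $r^5$ from $\overline D$. The exterior cone condition and Brownian oscillation bounds show that, except with probability $Cr^{c}$,
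\[
t_2\le\log(1/r),\qquad \diam W[t_0,t_2]\le r^{1/2},\qquad \diam W[t_1-r^6,t_2]\le r^2.
\]
Since the coupling error is much smaller than $r^5$, both $\tau$ and $\tau^\delta$ lie in $[t_1,t_2]$. The sets $W[0,t_0]$ and $W[t_1-r^6,t_2]$ are at least $r/2$ apart. Lemma~\ref{lem:end} therefore gives, for almost every $t\in[t_1-r^6,t_1]$,
\[
\dF\big(\LE(X^\delta[0,\tau^\delta]),\Lambda_\tau\big)\le\dF\big(\LE(X^\delta[0,t]),\Lambda_t\big)+Cr^{1/2}.
\]
By \eqref{eq:transfer} and \eqref{eq:rateT}, the left side exceeds $\delta^{c_3}+Cr^{1/2}$ with probability at most $Cr^c+Cr^{-7}\delta^{c_3}$. This is bounded by a positive power of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ident}]
Couple simple random walk so that it converges to $W$. Its exit times converge to $\tau_D$, by the exterior cone condition in the first case and by the Beurling estimate in the second. By Theorem~\ref{thm:univ}, the walk and its loop-erasure converge jointly to $(W[0,\tau_D],\Lambda_{\tau_D})$. The law of the limiting trace is $\mathfrak m$ in the first case, by \cite[Theorem~1.1]{CLS}. In the second, the joint limit is the coupling of Brownian motion with $\mathrm{SLE}_2$ in \cite[Theorem~1.2]{BS26}.
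\end{proof}

\begin{thebibliography}{99}
\bibitem{Barlow} M.~T. Barlow, \emph{Random Walks and Heat Kernels on Graphs}, Cambridge University Press, 2017.
\bibitem{BS26} N. Berestycki and I. Sauzedde, \emph{Brownian paths as loop-decorated SLEs}, arXiv:2602.04673.
\bibitem{Cai26} G. Cai, \emph{The Brownian loop-catcher}, arXiv:2607.18070.
\bibitem{CLS} G. Cai, X. Li and D. Shiraishi, \emph{Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers}, arXiv:2610.12047.
\bibitem{Delmotte} T. Delmotte, \emph{Parabolic Harnack inequality and estimates of Markov chains on graphs}, Rev. Mat. Iberoam. 15 (1999).
\bibitem{Fomin} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{HLT} Y. Hu, R. Lyons and P. Tang, \emph{A reverse Aldous--Broder algorithm}, arXiv:1907.10196.
\bibitem{Kozma} G. Kozma, \emph{The scaling limit of loop-erased random walk in three dimensions}, Acta Math. 199 (2007).
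\bibitem{Lawler80} G.~F. Lawler, \emph{A self-avoiding random walk}, Duke Math. J. 47 (1980).
\bibitem{LL} G.~F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.
\bibitem{LSW04} G.~F. Lawler, O. Schramm and W. Werner, \emph{Conformal invariance of planar loop-erased random walks and uniform spanning trees}, Ann. Probab. 32 (2004).
\bibitem{LPS} R. Lyons, Y. Peres and O. Schramm, \emph{Markov chain intersections and the loop-erased walk}, Ann. Inst. H. Poincar\'e Probab. Statist. 39 (2003).
\bibitem{SS18} A. Sapozhnikov and D. Shiraishi, \emph{On Brownian motion, simple paths, and loops}, Probab. Theory Related Fields 172 (2018).
\bibitem{Schramm} O. Schramm, \emph{Scaling limits of loop-erased random walks and uniform spanning trees}, Israel J. Math. 118 (2000).
\bibitem{SiSz} V. Sidoravicius and A.-S. Sznitman, \emph{Quenched invariance principles for walks on clusters of percolation or among random conductances}, Probab. Theory Related Fields 129 (2004).
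\bibitem{YY} A. Yadin and A. Yehudayoff, \emph{Loop-erased random walk and Poisson kernel on planar graphs}, Ann. Probab. 39 (2011).
\bibitem{Zhan} D. Zhan, \emph{Loop-erasure of plane Brownian motion}, arXiv:1001.3189.
\end{thebibliography}

\end{document}
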